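# Mode-coupling exponents for Fredrickson–Andersen models on trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the relaxation time of the oriented and unoriented Fredrickson–Andersen models on regular trees, at and just below the critical density. The result covers both the continuous and the discontinuous ergodicity-breaking transitions. The critical exponents are given by the Gamma-function equation of mode-coupling theory. We also prove the two-step relaxation law of that theory for the persistence function. This settles both open problems of Cancrini, Martinelli, Roberto and Toninelli, and confirms the exponents predicted by Perrupato and Rizzo.

## 1. Introduction

### The models

Fix integers $2\le j\le k$. For $0\le L\le\infty$, let $\mathbb T_L$ be the $k$-ary tree of depth $L$ with root $o$. Let $\mathbb B_L$ be the ball of radius $L$ in the $(k+1)$-regular tree. Each vertex $u$ is empty ($\sigma_u=0$) or occupied ($\sigma_u=1$), and vertices beyond the leaves count as empty. Let $\mu$ be the product Bernoulli($p$) measure and $q=1-p$.

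At rate one, each spin is resampled from Bernoulli($p$), provided its constraint holds:

* in the oriented model **OFA**, at least $j$ children must be empty;
* in the unoriented model **FA**, at least $j$ neighbours must be empty.

Write $\chi_u$ for the indicator of the constraint at $u$. The Dirichlet form is $\mathcal D(F)=\sum_u\mu(\chi_u\operatorname{Var}_uF)$. The relaxation time $T_{\rm rel}$ is the best constant in $\operatorname{Var}F\le T_{\rm rel}\mathcal D(F)$. For either model on $\mathbb T_L$, the *persistence function* is
$$\phi_L(t)=\mathbb P_\mu\big(\sigma_o(s)=1\text{ for all }s\le t\big).$$

Put $m=k-j+1$ and $G(v)=\mathbb P(\mathrm{Bin}(k,v)\ge m)$. Both models lose ergodicity at $p_c=\inf_{0<v\le1}v/G(v)$ [2]. There are two cases.

* If $j=k$, the transition is *continuous* and $p_c=1/k$. Set $f=0$ and $\lambda=1/2$.
* If $j<k$, the transition is *discontinuous*. The infimum is attained at a unique $f\in(0,1)$, and we set
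$$\lambda=\frac12\left(1+\frac{(k-j)(1-f)}{(j-1)f}\right).$$

We check in Section 2 that $\lambda\in[1/2,1)$. Define $a\in(0,1/2)$ and $b\in(0,1]$ by
$$\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\frac{\Gamma(1+b)^2}{\Gamma(1+2b)}=\lambda .$$
For $p=p_c-\varepsilon$, define $\xi$ and $\tau\in(0,\infty]$ by
$$\xi=L^{-1}+\varepsilon,\quad \tau=\xi^{-1/a}\quad (j=k);\qquad\quad \xi=L^{-1}+\sqrt\varepsilon,\quad \tau=\xi^{-1/a-1/b}\quad (j<k).$$

### Results

Positive constants $c,C,\varepsilon_0$, and those implicit in $\asymp$, depend only on $k$ and $j$.

**Theorem 1.** For $0\le\varepsilon\le\varepsilon_0$ and $1\le L\le\infty$, each of the models OFA on $\mathbb T_L$, FA on $\mathbb T_L$ and FA on $\mathbb B_L$ satisfies
$$T_{\rm rel}\asymp\tau .$$

**Theorem 2.** In the same range of parameters, the following hold for both models on $\mathbb T_L$.

1. If $j=k$, then $\phi_L(t)\le Ct^{-a}$ for $t\ge1$, and $\phi_L(t)\ge ct^{-a}$ for $1\le t\le c\tau$.
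2. If $j<k$, then for $1\le t\le\tau$,
$$ct^{-a}-C(t/\tau)^b\ \le\ \phi_L(t)-f\ \le\ Ct^{-a}-c(t/\tau)^b .$$

In particular, at $p=p_c$ we have $\phi_\infty(t)-f\asymp t^{-a}$ for $t\ge1$.

Part 2 is the two-step relaxation of mode-coupling theory [8]. The persistence approaches the plateau $f$ as $t^{-a}$, crosses it at a time of order $\xi^{-1/a}$, and leaves it as $-(t/\tau)^b$ (von Schweidler's law). Two examples of Theorem 1, with rounded exponents, are:

| Model | $\lambda$ | $T_{\rm rel}$ at $p_c$, depth $L$ | $T_{\rm rel}$ at $p_c-\varepsilon$, infinite tree |
|---|---|---|---|
| $j=k$, any $k$ | $1/2$ | $L^{2.530}$ | $\varepsilon^{-2.530}$ |
| $k=3,\ j=2$ | $2/3$ | $L^{4.374}$ | $\varepsilon^{-2.187}$ |

Together with [1, Theorem 3], Theorem 1 also shows that the critical OFA model with $j=k$ has mixing time $\asymp L^{1+1/a}$.

### Previous work

Martinelli and Toninelli [2] identified $p_c$. They proved that $T_{\rm rel}$ is bounded in $L$ below $p_c$ and exponential in $L$ above it.

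For OFA with $j=k$, Cancrini, Martinelli, Roberto and Toninelli [1] proved $cL^2\le T_{\rm rel}\le CL^{C}$ at $p_c$, and $c\varepsilon^{-2}\le T_{\rm rel}\le C\varepsilon^{-C}$ on the infinite tree. They posed two problems.

1. Find the exact exponents, and decide whether the exponent $2$ is sharp.
2. Decide whether $T_{\rm rel}$ is polynomial in $L$ at a discontinuous transition. For $k=3$, $j=2$ they had the lower bound $cL^2$ and conjectured a polynomial upper bound.

Theorem 1 answers both. To my knowledge, no exact exponent had been proved for any of these models, and no polynomial upper bound was known for $j<k$.

In physics, mode-coupling behaviour was found numerically in [4, 5, 6]. For $k=3$, $j=2$, the fitted exponent of $1/\varepsilon$ was between $2.7$ and $3$, while the analytic argument of [7] gave $7.53$. Perrupato and Rizzo [3] obtained the value of $\lambda$ used here. They assumed, on numerical evidence, that histories in which the neighbours blocking a site switch more than once are negligible.

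### Method

We prove two inequalities that bound $\phi_{n+1}$ in terms of earlier levels and involve the same $\lambda$. The lower one is a rigorous form of the one-switch count of [3].

The upper one is the main new step, and it does not classify histories. We insert recursively built trial functions into a Thomson-type variational principle. Their time correlations obey a polynomial recursion that contracts at the plateau, with factor $p_c$. Their norms may grow very fast, so we smooth them once every $\ell$ levels. The contraction accumulated in between pays for the smoothing.

Explicit sub- and supersolutions then give Theorem 2, and a spectral argument gives Theorem 1.

## 2. Preliminaries and the two inequalities

We decrease $\varepsilon_0$ finitely many times without comment. Norms and inner products of functions of the spins are those of $L^2(\mu)$. The depth $n$ is always finite.

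**The polynomial $G$.** The derivative $G'(v)$ is a positive multiple of $v^{m-1}(1-v)^{j-1}$. If $j=k$, then $G$ is strictly concave. If $j<k$, it is first strictly convex and then strictly concave. In that case $vG'-G$ has derivative $vG''$ and goes from $0$ to $-1$. It therefore has a single zero in $(0,1)$, namely $f$, and this zero lies in the concave part. In both cases
$$p_cG(f)=f<p_c<1,\quad p_cG'(f)=1,\quad G''(f)<0,\quad p_cG(v)<v\ \text{ for }v\in(0,1]\setminus\{f\}.$$

Let $\pi_i=\mathbb P(\mathrm{Bin}(k-2,f)=m-i)$ and $D=p_ck(k-1)\pi_1>0$. Then $\lambda=(\pi_1+\pi_2)/(2\pi_1)$ and $G''(f)=k(k-1)(\pi_2-\pi_1)$. Hence $\lambda\in[1/2,1)$, and for small $g$,
$$pG(f+g)=f+g-D(1-\lambda)g^2-\varepsilon G(f+g)+O(|g|^3).\tag{2.1}$$

**Transforms.** Write $\widetilde U(z)=z\int_0^\infty e^{-zt}U(t)\,dt$. A *positive exponential sum* is a finite sum $U(t)=\sum\nu_ie^{-\omega_it}$ with $\nu_i,\omega_i\ge0$. Such sums satisfy $U(t)\le\widetilde U(1/t)$, and they are preserved by polynomials with nonnegative coefficients.

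By reversibility, $\phi_n$ is a positive exponential sum. In particular $|t\phi_n'(t)|\le1$. The resolvent variational formula gives
$$\widetilde\phi_n(z)=\sup\{2\mu(F)-\|F\|^2-\mathcal D(F)/z:\ F=0\text{ on }\{\sigma_o=0\}\}.$$
Since $\mathcal D^{\rm FA}\ge\mathcal D^{\rm OFA}$, both models satisfy
$$\phi_n(t)\le\widetilde\phi_n^{\,\rm OFA}(1/t).\tag{2.2}$$
For fixed $n$, irreducibility gives $\widetilde\phi_n(z)\le C_nz$, uniformly for $p$ near $p_c$. Finite speed of propagation gives $\phi_n(t)\to\phi_\infty(t)$.

**Power sums.** For $\theta,\theta'<1/2$ put
$$\Lambda(\theta,\theta')=\frac{\Gamma(1-\theta)\Gamma(1-\theta')}{\Gamma(1-\theta-\theta')}.$$
Then $\Lambda(0,\theta')=1$. By strict log-convexity of $\Gamma$, the derivative $\partial_\theta\Lambda$ has the sign of $-\theta'$. This shows that $a$ and $b$ are well defined, and that
$$\operatorname{sgn}(\lambda-\Lambda(a,\theta))=\operatorname{sgn}(\theta-a),\qquad \operatorname{sgn}(\lambda-\Lambda(-b,-\theta))=\operatorname{sgn}(\theta-b).\tag{2.3}$$

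Fix $\eta\in(0,1/4]$ with $2a(1+\eta)^2<1$. A *power sum* is an expression $P(s)=\sum_ic_is^{-\theta_i}$ on $(0,1]$, with at most six terms and with $\theta_i\in[-2,a(1+\eta)]$. Put $\|P\|=\sum|c_i|$ and
$$N^-(P)=\sum_{i,l}c_ic_l\big(\lambda-\Lambda(\theta_i,\theta_l)\big),\qquad N^+(P)=\sum_{i,l}c_ic_l\,\frac{\lambda-\Lambda(\theta_i,\theta_l)}{\Lambda(\theta_i,\theta_l)}.$$
Corresponding coefficients of these two quadratic forms have the same sign.

**Proposition 3 (lower inequality).** For either model let $g_n=\phi_n-f$. Let $P$ be a nonincreasing power sum with $\|P\|\le c$, and let $t>0$. If $g_n(st)\ge\min(P(s),\|P\|^{1/2})$ for all $s\in(0,1]$, then
$$g_{n+1}(t)\ge P(1)+DN^-(P)-C\|P\|^{5/2}-C\varepsilon(f+\|P\|).$$

**Proposition 4 (upper inequality).** For OFA let $\bar g_n(t)=\widetilde\phi_n(1/t)-f$. Let $P$ be a power sum with $\|P\|\le c$, with nonnegative coefficients if $j=k$, and let $t>0$. If $\bar g_i(st)\le P(s)$ for all $i\le n$ and $s\in(0,1]$, then
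$$\bar g_{n+1}(t)\le P(1)+\frac{D}{1-p_c}N^+(P)-cf\varepsilon+C\|P\|^{2+2\eta}+\frac Ct .$$

## 3. Proof of the lower inequality

Measure time in units of $t$. While the root of $\mathbb T_{n+1}$ is occupied, its $k$ subtrees evolve as independent stationary copies of the model on $\mathbb T_n$. This holds for FA too, because an occupied parent contributes nothing to a constraint. Therefore $\phi_{n+1}(t)/p$ is at least the probability of the *blocking event* that, at each time in $[0,1]$, at least $m$ of these copies have an occupied root.

For a continuous nonincreasing $\psi$ on $(0,1]$, let
$$Q[\psi]=\int_0^1\big(\psi(1-s)-\psi(1)\big)\,(-d\psi(s)).$$
This is the $(-d\psi)^{\otimes2}$-measure of $\{s+s'>1\}$. We take
$$h=\|P\|^{1/2},\qquad \psi=f+\min(P,h),\qquad \varphi=\phi_n(t),\qquad \psi^*=\max(\psi,\varphi).$$
Then $|\psi-f|\le h$ and $\varphi\ge\psi(1)$.

Call a copy *persistent* if its root is occupied throughout $[0,1]$. For a nonpersistent copy, let $I$ and $J$ be the lengths of the initial and final occupied periods, so that $I+J\le1$. By stationarity,
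$$\mathbb P(\text{nonpersistent},\,I>s)=\mathbb P(\text{nonpersistent},\,J>s)=\phi_n(st)-\varphi\ge\psi^*(s)-\varphi .$$
By quantile coupling, choose $0\le I'\le I$ and $0\le J'\le J$ for which these probabilities equal $\psi^*(s)-\varphi$. Do so independently for each copy. Call a nonpersistent copy *inert* if $I'=J'=0$. A copy is inert with probability at least $1-\varphi-4h$.

The blocking event occurs if at least $m$ copies are persistent. It also occurs if, for some ordered pair $i\ne l$:

* copies $i$ and $l$ are nonpersistent, with $I'_i+J'_l>1$;
* of the other copies, $m-1$ are persistent and $j-2$ are inert.

All these events are disjoint. Indeed, $i$ and $l$ are the only copies that are neither persistent nor inert. If both orders of the pair occurred, then $I_i+J_i+I_l+J_l>2$, which is impossible.

If $Q[\psi^*]>0$, then $|\varphi-f|\le h$, and the pair events have total probability at least
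$$k(k-1)\tbinom{k-2}{m-1}\varphi^{m-1}(1-\varphi-4h)^{j-2}\,Q[\psi^*].$$
So in all cases
$$\phi_{n+1}(t)\ge pG(\varphi)+(D-Ch-C\varepsilon)\,Q[\psi^*].$$

Let $e=\min(\varphi-\psi(1),2h)$. The measure $-d\psi$ has mass at most $2h$, and $-d\psi^*$ is obtained from it by removing mass at most $e$. Thus $Q[\psi^*]\ge Q[\psi]-4he$. Also $pG(\varphi)\ge pG(\psi(1))+ce$. For small $h$ it follows that
$$\phi_{n+1}(t)\ge pG(f+P(1))+(D-Ch-C\varepsilon)\,Q[\psi].\tag{3.1}$$

Since $|P(s)|\le\|P\|s^{-1/2}$, the truncation at $h$ affects only $s\le\|P\|$. Hence
$$0\le Q[P]-Q[\psi]\le2\int_0^{\|P\|}|P'(s)|\big(P(1-s)-P(1)\big)ds\le C\|P\|^{5/2}.$$
Finally,
$$\int_0^1\theta s^{-\theta-1}\big((1-s)^{-\theta'}-1\big)ds=1-\Lambda(\theta,\theta').$$
This is the beta integral for $\theta<0$, and it extends analytically to $\theta<1$. Therefore $Q[P]=N^-(P)+(1-\lambda)P(1)^2$. Substituting in (3.1) and using (2.1) proves Proposition 3. ∎

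## 4. Trial functions

Sections 4 and 5 concern OFA only.

### One level of the tree

Let $H_n$ be minus the generator on $\mathbb T_n$. On $\mathbb T_{n+1}$, let $A$ be the sum of the $k$ copies of $H_n$ acting on the subtrees, and let $\chi=\chi_o$. Every function splits orthogonally as $F_0+(\sigma_o-p)F_1$, with $F_0,F_1$ independent of $\sigma_o$, and
$$H_{n+1}\big(F_0+(\sigma_o-p)F_1\big)=AF_0+(\sigma_o-p)(A+\chi)F_1.\tag{4.1}$$

For $z>0$ and a nonnegative operator $H$, put
$$|F|_H^2=\langle F,z(z+H)^{-1}F\rangle=\sup_{F'}\{2\langle F,F'\rangle-\|F'\|^2-\langle F',HF'\rangle/z\}.$$
An occupied root empties at rate $q\chi$. So $\phi_{n+1}(t)=p\langle1,e^{-t(A+q\chi)}1\rangle$ and $\widetilde\phi_{n+1}(z)=p|1|^2_{A+q\chi}$. Completing the square in the supremum gives, for $\vartheta>0$,
$$|F+Y|^2_{H+\vartheta\chi}\le|F|_H^2+\frac z\vartheta\|Y\|^2\qquad\text{whenever }Y=\chi Y.\tag{4.2}$$

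A *trial function* on $\mathbb T_n$ is a real function $X$ that equals $1$ on $\{\sigma_o=1\}$. Its mean is $v=\mu(X)$, which will always lie in $[0,1]$. Its *covariance* is the positive exponential sum
$$\kappa(t)=\langle X-v,e^{-tH_n}(X-v)\rangle .$$

Let $\mathbf G$ be the multilinear polynomial that agrees on $\{0,1\}^k$ with the indicator that at least $m$ coordinates equal $1$. Thus $\mathbf G(v,\dots,v)=G(v)$. Place a copy $X^{(i)}$ of $X$ on each subtree of $\mathbb T_{n+1}$ and set
$$W=1-\mathbf G(X^{(1)},\dots,X^{(k)}).$$
If $\chi=0$, at least $m$ arguments equal $1$, and then $\mathbf G=1$. Hence $W=\chi W$.

Expanding $\mathbf G$ about $(v,\dots,v)$ shows that $\mu(W)=1-G(v)$ and
$$\langle W,e^{-tA}W\rangle-\mu(W)^2=M_v(\kappa(t)),\qquad M_v(\kappa):=\sum_{\emptyset\ne S\subseteq[k]}\big(\partial_S\mathbf G(v,\dots,v)\big)^2\kappa^{|S|}.$$
In particular $\|W\|\le C(1+\|X\|)^k$.

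Let $Z$ have independent Bernoulli($v$) coordinates. By Parseval's identity, the values of $M_v$, $M_v'$, $M_v''$ at $v(1-v)$ are
$$\operatorname{Var}\mathbf G(Z),\qquad \sum_i\mathbb E(\partial_i\mathbf G(Z))^2,\qquad \sum_{i\ne l}\mathbb E(\partial_i\partial_l\mathbf G(Z))^2 .$$
Here $\partial_i\mathbf G(Z)$ is an indicator, and $|\partial_i\partial_l\mathbf G(Z)|$ indicates that $m-1$ or $m-2$ of the other coordinates equal $1$. With $\kappa_*=f(1-f)$, we obtain
$$M_v(v(1-v))=G(v)(1-G(v)),\qquad M_v'(v(1-v))=G'(v),\qquad p_cM_f''(\kappa_*)=2D\lambda.\tag{4.3}$$

Given $\gamma\in[0,1]$ and a *smoothing time* $\Delta\ge0$, define
$$W'=e^{-\Delta A}W,\qquad J=1+\gamma W'/q,\qquad X'=1-(1-\sigma_o)J=p-\gamma W'+(\sigma_o-p)J.$$
Then $X'$ is a trial function on $\mathbb T_{n+1}$. Its mean is $p-\gamma(1-G(v))$, and $\|X'\|\le C(1+\|W'\|)$. By (4.1), its covariance is
$$\kappa^{\rm new}(t)=\gamma^2M_v(\kappa(t+2\Delta))+pq\langle J,e^{-t(A+\chi)}J\rangle.\tag{4.4}$$

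**Lemma 5.** Put $B=C(1+\Delta)^2(1+\|W\|^2)$. For all $z>0$,
$$\widetilde\phi_{n+1}(z)\le pG(v)^2+p\,\widetilde{M_v(\kappa)}(z)+Bz,\tag{4.5}$$
$$pq|J|^2_{A+\chi}\le q\widetilde\phi_{n+1}(z)+Bz,\tag{4.6}$$
$$\widetilde{\kappa^{\rm new}}(z)\le q\widetilde\phi_{n+1}(z)+\gamma^2\widetilde{M_v(\kappa)}(z)+Bz.\tag{4.7}$$

*Proof.* For (4.5), apply (4.2) to $1=(1-W)+W$, with $H=A$ and $\vartheta=q$.

For (4.6), let $Y=\int_0^\Delta e^{-sA}W\,ds$. Then $\|Y\|\le\Delta\|W\|$ and $W'=W-AY$, so
$$J=J_0-\tfrac\gamma q(A+\chi)Y,\qquad J_0=1+\tfrac\gamma q(W+\chi Y).$$
By (4.2) with $H=A+q\chi$ and $\vartheta=p$,
$$|J_0|^2_{A+\chi}\le|1|^2_{A+q\chi}+Cz(1+\Delta)^2\|W\|^2 .$$
The operator $z(z+A+\chi)^{-1}(A+\chi)$ has norm at most $z$. Hence
$$|J|^2_{A+\chi}-|J_0|^2_{A+\chi}\le Cz\|J+J_0\|\,\|Y\|.$$
This proves (4.6). Since $\kappa$ is nonincreasing, (4.7) follows from (4.4) and (4.6). ∎

The next lemma passes bounds on transforms through $M_v$.

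**Lemma 6.** Let $\kappa$ be a positive exponential sum. Let $\bar M:\mathbb R\to\mathbb R$ be convex and equal to $M_v$ on a nondegenerate interval containing $[0,\kappa(0)]$. Suppose that $\widetilde\kappa(z)\le\widetilde U(z)+Rz$ for all $z\ge z_0$, where $R\ge0$ and $Ue^{-z_0t}$ is integrable. Then
$$\widetilde{M_v(\kappa)}(z)\le\widetilde{\bar M(U)}(z)+M_v'(\kappa(0))\,Rz\qquad(z\ge z_0).$$

*Proof.* By convexity, $M_v(\kappa)-\bar M(U)\le M_v'(\kappa)(\kappa-U)$. Write $M_v'(\kappa(t))=\sum\nu_ie^{-\omega_it}$ with $\nu_i,\omega_i\ge0$. The transform of the right side is
$$\sum_i\nu_i\frac z{z+\omega_i}(\widetilde\kappa-\widetilde U)(z+\omega_i)\le Rz\sum_i\nu_i .\qquad∎$$

### Boundedly many levels

**Lemma 7.** Let $X$ be a trial function on $\mathbb T_n$ with mean $v_0$. Suppose that $\widetilde\kappa(z)\le v_0(1-v_0)+Rz$ for all $z>0$, where $R\ge1$. Put $v_{i+1}=pG(v_i)$. Then, for each $r\ge1$,
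$$\widetilde\phi_{n+r}(z)\le v_r+C_rRz .$$
Moreover, there is a trial function on $\mathbb T_{n+r}$ with mean $v_r$, norm at most $C_r$, and covariance transform at most $v_r(1-v_r)+C_rRz$. The constant $C_r$ depends only on $k,j,r$ and an upper bound for $\|X\|$.

*Proof.* Take $\gamma=p$ and $\Delta=0$, so that $X'$ has mean $v_1$. Lemma 6 with constant $U$ gives
$$\widetilde{M_{v_0}(\kappa)}(z)\le G(v_0)(1-G(v_0))+C_1Rz .$$
Insert this in (4.5) and (4.7). Since $qv_1+v_1(p-v_1)=v_1(1-v_1)$, we get the case $r=1$. Now iterate. ∎

Apply Lemma 7 to $X\equiv1$. The iterates of $p_cG$ starting from $1$ decrease to $f$. Using also $\widetilde\phi_n(z)\le C_nz$ for $n<r$, we find
$$\limsup_{z\to0}\ \sup_{n\ge0,\ 0\le\varepsilon\le\varepsilon_0}\widetilde\phi_n(z)\le f.\tag{4.8}$$

### All levels

From now on take
$$\gamma=\frac{p-v}{1-G(v)},$$
so that $X'$ has the same mean $v$ as $X$. At $(p,v)=(p_c,f)$ we have $\gamma=p_c$. By (4.3), the map $\kappa\mapsto qf+\gamma^2M_v(\kappa)$ then fixes $\kappa_*$, with derivative $p_c<1$.

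Fix $\rho\in(p_c,1)$ and $\delta_0\in(0,1)$ such that, for all $(p,v)$ near $(p_c,f)$,
$$\gamma^2M_v'(\kappa_*+\delta_0)\le\rho.\tag{4.9}$$

**Proposition 8.** There are constants $\delta_1,\Delta,n_0,B$ with the following property. For $\varepsilon\le\varepsilon_0$ and $v\ge0$ with $|v-f|\le\delta_1$, there are trial functions $X_n$ on $\mathbb T_n$, $n\ge n_0$, with mean $v$ and covariances $\kappa_n$, such that
$$\|X_n\|\le B,\qquad \kappa_n(\Delta)\le\kappa_*+\delta_0 .$$
Moreover, (4.5) and (4.7) hold with $\kappa=\kappa_n$, $\kappa^{\rm new}=\kappa_{n+1}$ and this $B$.

*Proof.* Let $\alpha>0$ be small. In this proof, $C$ does not depend on $\alpha$ or on the later choices. Take $\delta_1=\alpha$ and $\varepsilon_0\le\alpha$. By (4.9),
$$qf+\gamma^2M_v(\kappa_*+s)\le\kappa_*+\rho s+C\alpha\qquad(0\le s\le\delta_0).\tag{4.10}$$
Choose $\ell$ with $\rho^\ell\le\alpha$. A *cycle* consists of $\ell$ steps $X\mapsto X'$ with smoothing time $0$, followed by one step with smoothing time $\Delta$. We show that a cycle preserves the conditions
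$$\|X\|\le B_0,\qquad\kappa(\Delta)\le\kappa_*+\delta_0.\tag{4.11}$$

*The initial function.* Choose $r$, and then $\varepsilon_0$, so that the iterate $v_r$ starting from $v_0=1$ satisfies $|v_r-f|\le\alpha$. For any $n_0\ge r$, Lemma 7 applied to the constant $1$ gives a trial function $X$ on $\mathbb T_{n_0}$. Multiply $1-X$ by $(1-v)/(1-v_r)$, so that the mean becomes $v$. The result has norm at most $B_0=B_0(r)$, and
$$\kappa(\Delta)\le\widetilde\kappa(1/\Delta)\le\kappa_*+C\alpha+C_r/\Delta .$$
So (4.11) holds when $\Delta$ is large. We enlarge $B_0$, if necessary, to exceed the constant in (4.13) below.

*The remaining parameters.* In a cycle starting from $\|X\|\le B_0$, all the functions $X$ and $W$ have norm at most some $B_1=B_1(B_0,\ell)\ge1$. This bound does not depend on $\Delta$ or $n_0$. Put $\beta=\alpha^2/B_1^2$. By (4.8), we can fix $\Delta\ge1$ so large that, in addition,
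$$B_1^2/\Delta\le\alpha,\qquad \widetilde\phi_n(1/\Delta)\le f+\beta\quad\text{for all }n .$$

Let $\psi_n(t)=\langle1,e^{-t(A+\chi)}1\rangle$. This is the probability that the root of $\mathbb T_{n+1}$ is not resampled by time $t$, and it is at most $\phi_{n+1}(t)/p$.

On the infinite tree at $p_c$, a given vertex is the root of an infinite occupied $m$-ary subtree with probability $f$. Such a subtree never changes. So with probability at least $G(f)$ the root is never resampled. By finite speed of propagation, $\psi_n(2\Delta)$ converges to its critical infinite-volume value as $(n,p)\to(\infty,p_c)$. We can therefore fix $n_0$ and $\varepsilon_0\le\beta$ such that
$$G(f)-\beta\le\psi_n(2\Delta)\le\psi_n(\Delta)\le G(f)+C\beta\qquad(n\ge n_0).\tag{4.12}$$

*The unsmoothed steps.* By (4.4), and by (4.6) with smoothing time $0$ and $z=1/\Delta$,
$$\kappa^{\rm new}(\Delta)\le\gamma^2M_v(\kappa(\Delta))+qf+C\alpha .$$
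By (4.10), these steps preserve $\kappa(\Delta)\le\kappa_*+\delta_0$ if $\alpha$ is small. After $\ell$ of them we have $\kappa(\Delta)\le\kappa_*+C\alpha$.

*The smoothing step.* At this step,
$$\|1-W'\|^2=G(v)^2+M_v(\kappa(2\Delta))\le G(f)+C\alpha,\qquad\text{so}\qquad\|X'\|\le C.\tag{4.13}$$
This restores the norm bound. To restore the covariance bound, put $E=e^{-\Delta(A+\chi)/2}$ and $h=E^21$. Expanding $\|E(1-W')\|^2\le\|1-W'\|^2$ gives
$$\|EW'\|^2\le\|1-W'\|^2-\psi_n(\Delta)+2\langle h,W'\rangle\le C\alpha+2\langle h,W'\rangle .$$
We use $W=\chi W$, the inequality $(1-e^{-s})^2\le s$, and $\Delta\ge1$ to get
$$|\langle h,W'\rangle|\le\|W\|\big(\|\chi h\|+\|(1-e^{-\Delta A})h\|\big)\le2B_1\sqrt{\Delta\langle h,(A+\chi)h\rangle}.$$
By convexity of $\psi_n$ and (4.12),
$$\Delta\langle h,(A+\chi)h\rangle=-\Delta\psi_n'(2\Delta)\le\psi_n(\Delta)-\psi_n(2\Delta)\le C\beta .$$
Hence $\|EW'\|^2\le C\alpha$. Since $\|E1\|^2=\psi_n(\Delta)$, it follows that $pq\|EJ\|^2\le qf+C\sqrt\alpha$. Now (4.4) and (4.10) give
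$$\kappa^{\rm new}(\Delta)\le\kappa_*+C\sqrt\alpha\le\kappa_*+\delta_0$$
for small $\alpha$.

Thus (4.11) is preserved, and we repeat the cycle indefinitely. Lemma 5 holds at every step with a common constant $B$. ∎

## 5. Proof of the upper inequality

Fix $v$ as in Proposition 8. Let $\bar M$ equal $M_v$ on $[0,\kappa_*+\delta_0]$, equal $0$ to the left of this interval, and follow its tangent line to the right. Then $\bar M$ is convex and nonnegative, and $\gamma^2\bar M$ is $\rho$-Lipschitz. So the equations
$$\Psi(x)=qx+\gamma^2\bar M(\Psi(x)),\qquad \Phi(x)=pG(v)^2+p\bar M(\Psi(x))$$
define Lipschitz functions on $\mathbb R$. They satisfy $\Psi(x)\ge qx$ and $\Phi\ge0$.

**Lemma 9.** Let $R\ge0$ and let $Ue^{-z_0t}$ be integrable. Suppose that $\widetilde U(z)\ge0$ and $\widetilde\phi_i(z)\le\widetilde U(z)+Rz$ for all $i\le n$ and $z\ge z_0$. Then, for $z\ge z_0$,
$$\widetilde\kappa_i(z)\le\widetilde{\Psi(U)}(z)+C(1+R)z\quad(n_0\le i\le n),\qquad \widetilde\phi_{n+1}(z)\le\widetilde{\Phi(U)}(z)+C(1+R)z .$$

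*Proof.* If $n<n_0$, use $\widetilde\phi_{n+1}(z)\le Cz$ and $\Phi\ge0$. Otherwise we prove $\widetilde\kappa_i\le\widetilde{\Psi(U)}+R'z$ by induction on $i$. It holds at $i=n_0$ for large $R'$, since $\widetilde\kappa_{n_0}(z)\le Cz$ and $\widetilde{\Psi(U)}\ge q\widetilde U\ge0$.

Assume it holds at $i$. Replacing $\kappa_i$ by the smaller function $\kappa_i(\cdot+\Delta)$ decreases $\widetilde{M_v(\kappa_i)}(z)$ by at most $z\Delta M_v(\kappa_i(0))\le Cz$. Lemma 6 applies to the shifted function, and with (4.9) it gives
$$\gamma^2\widetilde{M_v(\kappa_i)}(z)\le\gamma^2\widetilde{\bar M(\Psi(U))}(z)+(\rho R'+C)z .$$
For $i<n$, (4.7) now yields $\widetilde\kappa_{i+1}\le\widetilde{\Psi(U)}+(R+\rho R'+C)z$. The induction closes with $R'=(R+C)/(1-\rho)$. For $i=n$, use (4.5) instead. ∎

We next expand $\Phi$ at $v$. For $(p,v)$ near $(p_c,f)$, and for $x\ge0$ in a fixed neighbourhood of $f$, we have $\Psi(x)\in[0,\kappa_*+\delta_0]$. In this region $\Psi$ and $\Phi$ are jointly smooth in $(x,p,v)$.

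Put $d=v-pG(v)\ge0$. Then $\gamma=p-d/(1-G(v))$, and (4.3) gives
$$qv+\gamma^2M_v(v(1-v))=v(1-v)-pd+O(d^2).$$
Linearizing the equation for $\Psi$, we obtain
$$\Psi(v)=v(1-v)-\frac{pd}{1-p^2G'(v)}+O(d^2),\qquad \Phi(v)=v-\frac d{1-p^2G'(v)}+O(d^2).\tag{5.1}$$
At $x=v=f$ and $p=p_c$, implicit differentiation gives $\Psi'=1$ and $\Psi''=p_c^2M_f''(\kappa_*)/(1-p_c)$. Hence
$$\tfrac12\Phi''(v)=\frac{D\lambda}{1-p_c}+O(|v-f|+\varepsilon).\tag{5.2}$$
Because $\Phi$ is globally Lipschitz, it differs from its second-order Taylor polynomial at $v$ by at most $C|x-v|^{2+2\eta}$. This holds for all real $x$ if $j<k$, and for all $x\ge0$ if $j=k$.

*Proof of Proposition 4.* Take $v=f+P(1)$ and
$$U(t')=f+\sum_i\frac{c_i}{\Gamma(1-\theta_i)}(t'/t)^{-\theta_i}.$$
Then $\widetilde U(1/(st))=f+P(s)$, so Lemma 9 applies with $R=0$ and $z_0=1/t$.

Let $T$ be exponential with mean $t$. Then $\mathbb EU(T)=v$ and
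$$\lambda\operatorname{Var}U(T)-(1-\lambda)P(1)^2=N^+(P).$$
Also $\mathbb E|U(T)-v|^{2+2\eta}\le C\|P\|^{2+2\eta}$, because $(2+2\eta)\theta_i\le2a(1+\eta)^2<1$. Thus Lemma 9 gives
$$\widetilde\phi_{n+1}(1/t)\le\Phi(v)+\tfrac12\Phi''(v)\operatorname{Var}U(T)+C\|P\|^{2+2\eta}+C/t .$$
By (2.1), $d=\varepsilon G(v)+D(1-\lambda)P(1)^2+O(\|P\|^3)$. Inserting (5.1) and (5.2), we find
$$\bar g_{n+1}(t)\le P(1)+\frac D{1-p_c}N^+(P)-c\varepsilon G(v)+C\varepsilon\|P\|^2+C\|P\|^{2+2\eta}+C/t .$$
In both cases $G(v)\ge c(f+\|P\|)$; for $j=k$ this uses $v=\|P\|$. So for small $\|P\|$ the two terms containing $\varepsilon$ sum to at most $-cf\varepsilon$. ∎

## 6. Proof of Theorem 2

We construct three barriers. While a barrier is being verified, $c$ and $C$ do not depend on its parameters.

### 6.1. The critical upper bound

Let $S(t)=\big(1+(t/t_+)^{a\eta}\big)^{-1/\eta}$ with $t_+\ge1$. We claim that, for large $t_+$,
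$$\bar g_n(t)\le S(t)\le(t/t_+)^{-a}\qquad\text{for all }n\ge0,\ t>0.\tag{6.1}$$

Let $\delta>0$ be small. We have $\bar g_n\le p_c<1$, and $S\to1$ on bounded intervals as $t_+\to\infty$. By (4.8), we can thus choose $t_+$ so that (6.1) holds whenever $S(t)\ge\delta$. Since $\bar g_0(t)\le C/t$, we can also arrange that it holds for $n=0$.

Assume (6.1) up to level $n$, and suppose $S=S(t)<\delta$. The function $\log S$ is concave in $\log t$, with slope $-\theta$, where $\theta=a(1-S^\eta)$. Hence $S(st)\le P(s):=Ss^{-\theta}$.

The function $\Lambda(\theta,\theta)$ has negative derivative at $a$, so $N^+(P)\le-cS^{2+\eta}$. Also $1/t\le CS^{1/a}\le CS^{2+2\eta}$. Proposition 4 gives
$$\bar g_{n+1}(t)\le S-cS^{2+\eta}+CS^{2+2\eta}\le S$$
for small $\delta$. This proves (6.1).

### 6.2. The lower bound

Consider either model. We choose, in this order, $K$ large, $\delta$ small, $n_1$ large and $\varepsilon_0$ small, and finally $t_->0$ small. Let $\xi_n$ be the value of $\xi$ at $L=n+n_1$. Then $1\le\xi_n/\xi_{n+1}\le1+\xi_n$. Put
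$$x=(t/t_-)^{-a},\qquad y=K\xi_n(K\xi_n/x)^{b/a},\qquad R=\max(x,y)\ge K\xi_n,$$
$$P_n(t)=x+x^{1+\eta}-\sqrt{\xi_nx}\ -\ y-y^{1+\eta}+\sqrt{\xi_ny}.$$
Each square root is at most $R/\sqrt K$. Differentiating term by term shows that $P_n$ is decreasing in $t$ when $K$ is large.

Let $t_n$ be the time at which $y=\delta$, and let $h_0=(p_c-f)/2$. We claim that
$$g_n(t)\ge\min(P_n(t),h_0)\qquad(0<t\le t_n).\tag{6.2}$$
We always have $\phi_n(t)\ge pe^{-t}$. For small $t_-$, this proves (6.2) when $n=0$, and also whenever $x\ge\delta$.

Assume (6.2) at level $n$. Let $t\le t_n$ with $x\le\delta$, so that $R\le\delta$. The power sum $P(s)=P_n(st)$ has exponents
$$a,\quad a(1+\eta),\quad a/2,\quad -b,\quad -b(1+\eta),\quad -b/2,$$
and $\|P\|\le6R$.

In $N^-(P)$, the terms $x^2$ and $y^2$ have coefficient zero. By (2.3), the following products contribute positively: $x$ with $-y$; $x$ with each of $x^{1+\eta}$ and $-\sqrt{\xi_nx}$; and $-y$ with each of $-y^{1+\eta}$ and $\sqrt{\xi_ny}$. Bounding the other products in absolute value gives
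$$N^-(P)\ge c\big(xy+R^{2+\eta}+\sqrt K\,\xi_nR\big)-C\big(\delta^\eta xy+\sqrt{xy\,\xi_nR}+R^{2+2\eta}+\xi_nR\big).$$
For large $K$ and small $\delta$, the arithmetic–geometric mean inequality then yields
$$N^-(P)\ge c\big(R^{2+\eta}+\sqrt K\,\xi_nR\big).$$

For both types of transition, $\varepsilon(f+\|P\|)\le C\xi_nR$. Each term of $P_n(t)$ is proportional to a fixed power of $\xi_n$, so $|P_{n+1}(t)-P_n(t)|\le C\xi_nR$. Proposition 3 therefore gives
$$g_{n+1}(t)\ge P_{n+1}(t)+cR^{2+\eta}.\tag{6.3}$$

It remains to treat $t_n\le t\le t_{n+1}$. Our choices ensure $K\xi_n\le\delta$, so (6.3) applies at $t_n$ with $R=\delta$. We have $t_{n+1}/t_n\le1+C\xi_n$ and $|t\phi_{n+1}'(t)|\le1$. Thus
$$g_{n+1}(t)\ge P_{n+1}(t_n)+c\delta^{2+\eta}-C\xi_n\ge P_{n+1}(t),$$
provided $n_1$ is large and $\varepsilon_0$ is small. This proves (6.2).

For $t\le t_n$ we have $P_n\ge x/2-3y$. With the parameters now fixed, and since $\xi_L\le\xi$, we conclude that
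$$\phi_L(t)-f\ge ct^{-a}-C\big(t\,\xi^{1/a+1/b}\big)^b\qquad(t\ge1).\tag{6.4}$$
For $t>t_L$ this is trivial, because the right side is at most $-f$ once $C$ is large.

### 6.3. Leaving the plateau

Let $j<k$ and fix $L<\infty$. We choose $\beta$ and $\delta$ small, and then $K$ large. Put
$$\zeta=\xi/K,\qquad x=(t/t_+)^{-a},\qquad y=\beta\zeta(\beta\zeta/x)^{b/a},$$
$$P_n(t)=2x-\zeta(2-n/L)-y+y^{1+\eta}\qquad(0\le n\le L).$$
Then $\min(x,y)\le\beta\zeta$, and $P_n$ increases with $n$. Let $t^*$ be the time at which $y=\delta$. We claim that $\bar g_n\le P_n$ on $(0,t^*]$.

If $x\ge2\zeta+y$, the claim follows from (6.1). Otherwise $x\le3\zeta$, and so $1/t\le x^{1/a}\le C\zeta^2$. In this case the claim holds for $n=0$, because $\bar g_0(t)\le C/t-f\le-f/2\le P_0(t)$.

For the induction step take $P(s)=P_n(st)$. In $N^+(P)$ the term $y^2$ has coefficient zero. By (2.3), the products of $-y$ with the constant term and with $y^{1+\eta}$ contribute negatively. Hence
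$$N^+(P)\le-c\big(\zeta y+y^{2+\eta}\big)+C\big(xy+\zeta^2+y^{2+2\eta}\big).$$
Also $xy\le\beta\zeta y+3\zeta^2$. For small $\beta$ and $\delta$, Proposition 4 now gives
$$\bar g_{n+1}(t)\le P_n(t)+C\zeta^2-c\varepsilon .$$
Either $1/L\ge K\zeta/2$ or $\varepsilon\ge K^2\zeta^2/4$. For large $K$, the right side is therefore at most $P_n(t)+\zeta/L=P_{n+1}(t)$. This proves the claim.

With the parameters fixed, $t^*\asymp\tau$. At $t=t^*$ we have $x\le\beta\zeta\le\delta/8$. So, for all $n\le L$,
$$\bar g_n(t)\le2x-y/2\quad(t\le t^*),\qquad \bar g_n(t)\le-\delta/4\quad(t\ge t^*),\tag{6.5}$$
where the second bound uses that $\bar g_n$ is nonincreasing.

For finite $L$, Theorem 2 follows from (2.2), (6.1), (6.4) and (6.5). Letting $L\to\infty$ gives the infinite tree. ∎

## 7. Proof of Theorem 1

### 7.1. Lower bounds

For either model on $\mathbb T_L$, let $\omega_L$ be the infimum of $\mathcal D(F)/\|F\|^2$ over nonzero $F$ vanishing on $\{\sigma_o=0\}$. The spectral theorem for the process killed on this set gives $\phi_L(2t)\le e^{-\omega_Lt}\phi_L(t)$.

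By Theorem 2, $\phi_L(2t)\ge c\,\phi_L(t)$ for $1\le t\le c\tau$. Also $\omega_L\le1$, by taking $F=\sigma_o$. Hence $\omega_L\le C/\tau$. Every admissible $F$ satisfies $\operatorname{Var}F\ge q\|F\|^2$, so $T_{\rm rel}\ge c\tau$.

Deleting an edge at the centre of $\mathbb B_L$ leaves copies of $\mathbb T_L$ and $\mathbb T_{L-1}$. Take admissible functions $F,F'$ of norm one on these trees. Their product vanishes unless both ends of the deleted edge are occupied. Therefore, for FA,
$$\mathcal D_{\mathbb B_L}(FF')=\mathcal D_{\mathbb T_L}(F)+\mathcal D_{\mathbb T_{L-1}}(F'),\qquad \operatorname{Var}(FF')\ge1-p^2 .$$
It follows that $T_{\rm rel}(\mathbb B_L)\ge(1-p^2)/(\omega_L+\omega_{L-1})\ge c\tau$.

### 7.2. Reduction of the upper bounds to persistence

Let $T_n$ be the relaxation time of OFA on $\mathbb T_n$. By (4.1), $T_n\ge T_{n-1}$.

The FA Dirichlet form on $\mathbb T_L$ dominates that of OFA. On $\mathbb B_L$, it dominates that of two independent OFA chains on $\mathbb T_L$ and $\mathbb T_{L-1}$. Uniform Poincaré inequalities pass to the infinite trees through local functions. It thus suffices to prove $T_L\le C\tau$ for finite $L$.

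Suppose that $T_n>T_{n-1}$. By (4.1), the operator $A+\chi$ on the subtrees of $\mathbb T_n$ has an eigenfunction $F$ of norm one with eigenvalue $1/T_n$. Put $w=\mu(F)^2$. At $z=1/T_n$,
$$\widetilde\phi_n(1/T_n)\ge p|1|^2_{A+\chi}\ge pw/2.\tag{7.1}$$

Write the Hoeffding decomposition over the $k$ subtrees as $F=\mu(F)+\sum_iF_i+F_{\ge2}$. Here $F_i$ is centred and depends only on subtree $i$, and $F_{\ge2}$ collects the components involving at least two subtrees. On components involving $r$ subtrees we have $A\ge r/T_{n-1}$. Hence
$$\frac1{T_n}\ge\frac{1-w+\|F_{\ge2}\|^2}{T_{n-1}}+\|\chi F\|^2.\tag{7.2}$$

### 7.3. The discontinuous case

Since $T_n>T_{n-1}$, (7.2) implies $\|F_{\ge2}\|^2\le w$. So $F'=\sum_iF_i$ satisfies $\|F-F'\|^2\le2w$ and $\|F'\|^2\ge1-2w$.

If all children other than $i$ are empty, then $\chi=1$, because $k-1\ge j$. Conditioning on the other subtrees gives $\|\chi F'\|^2\ge q^{k-1}\|F_i\|^2$ for every $i$. Thus $\|\chi F'\|\ge c\|F'\|$. Since $\|\chi F\|^2\le1/T_n$, we obtain
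$$T_n^{-1/2}+\sqrt{2w}\ge c\sqrt{(1-2w)_+}\,.$$
Together with (7.1), this gives a constant $c_0>0$ such that
$$T_n>T_{n-1}\quad\Longrightarrow\quad T_n\le C\ \text{ or }\ \widetilde\phi_n(1/T_n)\ge c_0.\tag{7.3}$$

Now fix $v<f$ sufficiently close to $f$. By (6.5), $\widetilde\phi_n(z)\le v$ for $z\le1/t^*$ and $n\le L$. Hence $\widetilde\phi_n(z)\le v+t^*z$ for all $z>0$. By (5.1), $\Psi(v)\le v(1-v)$. Lemma 9 with $U\equiv v$ therefore gives
$$\widetilde\kappa_n(z)\le v(1-v)+C\tau z\qquad(z>0,\ n_0\le n\le L).$$

The iterates of $p_cG$ starting from $v<f$ tend to $0$. Fix $r$ such that the $r$-th iterate is at most $c_0/2$. Applying Lemma 7 to the functions $X_n$, whose norms are bounded, we get
$$\widetilde\phi_n(z)\le c_0/2+C\tau z\qquad(z>0,\ n\le L).$$
For $n<n_0+r$ this follows directly from $\widetilde\phi_n(z)\le C_nz$.

By (7.3), $T_n\le C\tau$ at every level $n\le L$ where $T_n$ increases. Since $T_0=1$, we conclude that $T_L\le C\tau$.

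### 7.4. The continuous case

Suppose $T_n>T_{n-1}$. By (7.1) and (6.1), $w\le CT_n^{-a}$. By (7.2), $T_{n-1}\ge(1-w)T_n$. Hence
$$T_{n-1}^a\ge(1-w)T_n^a\ge T_n^a-C .$$
The inequality $T_n^a\le T_{n-1}^a+C$ also holds when $T_n=T_{n-1}$. Summing gives
$$T_n\le C(n+1)^{1/a}.\tag{7.4}$$

It remains to prove $T_L\le C\varepsilon^{-1/a}$ when $\varepsilon>0$. We adapt the multiscale argument of [1, Section 2.1].

For $u\in\mathbb T_L$, let $\hat\mu_u$ average over the strict descendants of $u$, and let $\nabla_uF=F|_{\sigma_u=1}-F|_{\sigma_u=0}$. The variance inequality of [2, Section 4.1] states that
$$\operatorname{Var}F\le pq\sum_u\|\hat\mu_u\nabla_uF\|^2.\tag{7.5}$$

Let $h_u$ be the largest number of vertices in an occupied downward path starting at a child of $u$. On the infinite tree, the probability of an occupied downward path with $h$ vertices from a given vertex is at most $C/h$, by the critical branching estimate in [1, Section 1]. By a union bound, increasing $h$ by one multiplies this probability by at most $kp=1-k\varepsilon$. Thus
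$$\mu(h_u\ge h)\le C(1+h)^{-1}e^{-c\varepsilon h}.\tag{7.6}$$

On the event $\{h_u<h\}$, there is a subtree rooted at $u$, of depth less than $h$, all of whose outside children are empty. A union of such subtrees has the same property, so there is a largest one, $V$. The event $\{V=V_0\}$ does not depend on the spins in $V_0$.

The relaxation time on $V_0$ with empty boundary is at most $T_h$. Indeed, enlarging the tree can only decrease the Dirichlet form of a function of the spins in $V_0$. Condition on the spins outside $V_0$, apply the Poincaré inequality in $V_0$, and sum over $V_0$ and $u$. Each vertex is counted for at most $h$ choices of $u$, so
$$pq\sum_u\mu\big(1_{\{h_u<h\}}(\nabla_uF)^2\big)\le hT_h\mathcal D(F).\tag{7.7}$$

In (7.5), split $\nabla_uF$ according to the events $E_{u,i}=\{2^i-1\le h_u<2^{i+1}-1\}$, $i\ge0$. These depend only on the strict descendants of $u$. By Cauchy–Schwarz,
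$$\|\hat\mu_u(1_{E_{u,i}}\nabla_uF)\|^2\le\mu(E_{u,i})\,\mu\big(1_{E_{u,i}}(\nabla_uF)^2\big).$$
Minkowski's inequality, together with (7.4), (7.6) and (7.7), now gives
$$\sqrt{\operatorname{Var}F}\le C\sum_{i\ge0}e^{-c\varepsilon2^i}2^{i/(2a)}\sqrt{\mathcal D(F)}\le C\varepsilon^{-1/(2a)}\sqrt{\mathcal D(F)} .$$
Combined with (7.4), this proves $T_L\le C\min(L,\varepsilon^{-1})^{1/a}\le C\tau$. ∎
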